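# Beyond cofinal orbits: the Partition Principle in a permutation model without choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zapletal characterized the dynamical ideals whose permutation models satisfy well-ordered choice. We extend his characterization to the strictly stronger Partition Principle. Our main result is the construction, in ZFC, of a dynamical ideal whose model satisfies the Partition Principle but not the axiom of choice. In this model the cardinals are well-quasi-ordered and every linearly ordered family of nonempty sets has a choice function. The same ideal answers Zapletal's question on cone measures.

## 1. Introduction

A *dynamical ideal* consists of a group action $\Gamma\curvearrowright X$ and an invariant ideal $I$ on $X$ containing all singletons. Call a subgroup of $\Gamma$ *open* if it contains the pointwise stabilizer $\operatorname{pstab}(a)$ of some $a\in I$. The associated permutation model $W$ consists of the sets over the atoms $X$ that hereditarily have open stabilizers. It satisfies ZFA, set theory with atoms.

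We use three notions from [Z].

- The ideal has *cofinal orbits* if for each $a\in I$ there is $b\in I$ whose $\operatorname{pstab}(a)$-orbit is cofinal in $(I,\subseteq)$.
- It is *dynamically closed* if cofinally many $a\in I$ equal the fixed-point set of $\operatorname{pstab}(a)$.
- It *supports a cone measure* if there is a cofinal $\mathcal C\subseteq I$ in $W$ such that each subset of $\mathcal C$ in $W$ contains or misses some cone $\{c\in\mathcal C:a\subseteq c\}$, $a\in I$.

Let $\mathsf{AC_{WO}}$ denote choice for well-orderable families. The *Partition Principle* $\mathsf{PP}$ says that whenever $A$ surjects onto $B$, there is an injection from $B$ into $A$.

### Previous results

Zapletal [Z, Theorem 3.3] proved that cofinal orbits imply $W\models\mathsf{AC_{WO}}$, and proved the converse for dynamically closed ideals. This is the strongest choice principle treated in [Z]. He also showed that a cone measure implies cofinal orbits [Z, Theorem 3.5], and asked whether the converse can fail. Dynamical criteria are also known for dependent choice [KS] and the prime ideal theorem [B]. Young [Y] gives further topological examples.

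Pincus proved that $\mathsf{PP}$ implies $\mathsf{AC_{WO}}$ (see [P]). Whether $\mathsf{PP}$ implies $\mathsf{AC}$ is a classical problem [BM]. The same question has been asked about well-foundedness of the cardinals [HT, BK] and about the absence of infinite antichains of cardinals [FO]. To my knowledge, no permutation model of $\neg\mathsf{AC}$ was known to satisfy any of these three statements.

### New results

**Theorem 1.** *The permutation model of a dynamical ideal satisfies $\mathsf{PP}$ if and only if*

> $(*)$ *for every open $U$ there is an open $L\le U$ such that, for all open $K\le H\le U$, there is an $L$-equivariant injection $U/H\to U/K$.*

*It satisfies $\mathsf{AC_{WO}}$ if and only if $(*)$ holds with $H$ restricted to $H=U$.*

The case $H=U$ is Zapletal's theorem in the language of subgroups. Theorem 1 is easy. The real work is to show that $(*)$ can hold while choice fails.

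**Theorem 2 (ZFC).** *There is a dynamically closed dynamical ideal with cofinal orbits and $X\notin I$ whose permutation model satisfies the following.*

- **(a)** *$X$ is not linearly orderable, so $\mathsf{AC}$ fails. Moreover, $X$ injects into every non-well-orderable set.*
- **(b)** *Every set is equinumerous with $(X\times\kappa)\sqcup\lambda$ for some well-ordered cardinals $\kappa,\lambda$.*
- **(c)** *The Partition Principle holds.*
- **(d)** *Every nonempty family of sets has a member of minimal cardinality. For every sequence $(A_n)_{n<\omega}$ there are $m<n$ such that $A_m$ injects into $A_n$.*
- **(e)** *Every linearly orderable set is well-orderable, and every linearly ordered family of nonempty sets has a choice function.*

*Furthermore,*

- **(f)** *the ideal supports no cone measure.*

Thus, if ZF is consistent, (c), (d) and (e) together do not imply $\mathsf{AC}$ over ZFA. Part (f) answers Zapletal's question.

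**Scope and credit.** The literature is cited from memory. Models of $\mathsf{ZF}+\mathsf{PP}+\neg\mathsf{AC}$ have been announced in preprints. I recall one by F. Gilson, and there may be later ones. I cannot check these and do not use them. Even granting such a model, it would not give Theorem 2: the pure sets of a permutation model satisfy choice, and in ZF statement (e) implies $\mathsf{AC}$ [J, Chapter 9]. I claim no transfer to ZF.

The strategy of combining $\mathsf{AC_{WO}}$ with information about a single set appears in Ryan-Smith [R]. The construction below is modelled on HNN extensions and Fraïssé limits.

**Plan.** We want all small open subgroups to occur as point stabilizers in a single orbit (Proposition 11). The difficulty is that adding points to realize subgroups creates new subgroups. We encode open subgroups by submonoids of an inverse monoid, and show that a transfinite construction eventually handles all of them (Lemma 7).

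## 2. Proof of Theorem 1

We work in the ambient universe with choice, and $|A|$ always denotes cardinality there. We write $A\preceq B$ or $A\approx B$ if there is an injection or bijection, respectively, in $W$.

We use two standard facts ([J, Chapter 4], [Z, Section 2]). A map between sets of $W$ lies in $W$ exactly when it is equivariant for some open subgroup. A set of $W$ is well-orderable in $W$ exactly when some open subgroup fixes it pointwise.

For open $K\le U$, the $U$-set $U/K$ has a copy $T_K$ in $W$. Indeed, choose $a\in I$ with $\operatorname{pstab}(a)\le K$, and an enumeration $\vec a$ of $a$ by an ordinal. The set $K\vec a\in W$ has stabilizer $K$. Let $T_K$ be its $U$-orbit.

**The case $H=U$.** Here the condition says that $L$ fixes a point in every $T_K$. If $\mathsf{AC_{WO}}$ holds, take an open $L\le U$ fixing a choice function for the well-orderable family of all $T_K$.

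Conversely, suppose $U$ fixes each member of a family of nonempty sets. Every member contains a $U$-orbit, and hence an $L$-fixed point. Choosing such points gives a choice function in $W$.

**$(*)$ implies $\mathsf{PP}$.** Let $f:A\to B$ be a $U$-equivariant surjection. Over each $U$-orbit of $B$ choose one $U$-orbit of $A$. The restriction of $f$ to it has the form $U/K\to U/H$ with $K\le H$. The reverse injections supplied by $(*)$ have disjoint ranges. Their union is an $L$-equivariant injection $B\to A$.

**$\mathsf{PP}$ implies $(*)$.** We first recall Pincus's proof of $\mathsf{AC_{WO}}$, which works in ZFA. Suppose $(A_\xi)_{\xi<\theta}$ is a counterexample of least length. Then $\theta$ is a limit ordinal and each $C_\xi=\prod_{\eta\le\xi}A_\eta$ is nonempty.

Recursively put $D_\xi=\{\xi\}\times\lambda_\xi\times C_\xi$, where $\lambda_\xi$ is the least ordinal that does not inject into $\bigcup_{\eta<\xi}D_\eta$. By $\mathsf{PP}$ there is an injection
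$$j:\bigcup_{\xi<\theta}(\{\xi\}\times\lambda_\xi)\to\bigcup_{\xi<\theta} D_\xi .$$
For each $\xi$ there is a least $\zeta$ such that $j(\xi,\zeta)\in D_\eta$ for some $\eta\ge\xi$. The last coordinate of $j(\xi,\zeta)$ selects an element of $A_\xi$. This gives a choice function, a contradiction.

Now fix $U$. For open $K\le H\le U$, the set of injections $T_H\to T_K$ in $W$ is fixed by $U$, and is nonempty by $\mathsf{PP}$. By $\mathsf{AC_{WO}}$, the family of these sets has a choice function. Any open $L\le U$ fixing it witnesses $(*)$. ∎

Condition $(*)$ is strictly stronger than its case $H=U$. The full symmetric group of an uncountable set $X$, with the ideal of countable sets, has cofinal orbits [Z]. But a map $[X]^2\to X^2$ supported by a countable set $a$ sends every pair disjoint from $a$ into $a^2$. It is therefore not injective, and $\mathsf{PP}$ fails.

## 3. Extending an inverse monoid

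### Preliminaries

By the Wagner–Preston theorem [H, Chapter 5], an *inverse monoid* $S$ can be represented faithfully as a monoid of partial bijections of a set of size $|S|$, containing the identity and closed under inversion $s\mapsto s^*$. Products are compositions, with the right factor applied first.

The idempotents are the partial identities in $S$. In particular, $s^*s$ and $ss^*$ are the identities on the domain and range of $s$. The natural order, defined by $s\le s'\iff s=ss^*s'$, is inclusion of maps. It is compatible with products and inversion.

Call $u$ *total* if $u^*u=1$. For total $u,v$ and arbitrary $s$,
$$u^*v=1\iff u=v,\qquad\qquad u^*su=1\iff uu^*\le s. \tag{1}$$

A *closed submonoid* is a submonoid that is closed under inversion and upward closed. For example, $\{1\}$ is closed. We write $D^\uparrow$ for the upward closure of $D$.

We use Schein's coset action [H, Section 5.8]. For every closed submonoid $\Sigma$ there is an action of $S$ by partial bijections on a set $P$ with $|P|\le|S|$, and a point $\pi\in P$, such that
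$$s\pi=\pi\iff s\in\Sigma,\qquad\qquad s\pi\text{ is defined}\iff s^*s\in\Sigma. \tag{2}$$
Explicitly, $P$ is $\{v:v^*v\in\Sigma\}$ modulo the relation $v^*v'\in\Sigma$. The point $\pi$ is $[1]$, and $s[v]=[sv]$ whenever $(sv)^*sv\in\Sigma$.

### One extension step

Let $S$ be infinite. A *datum* over $S$ is a tuple $(\Sigma,g,r_1,r_2,k)$, where $\Sigma$ is a closed submonoid, $g,k\in S$ are idempotents, $r_1,r_2\in S$, and
$$r_ir_i^*<g\le\sigma\quad(i=1,2;\ \sigma\in\Sigma),\qquad r_1^*r_1=r_2^*r_2,\qquad r_1^*r_2=r_1^*r_1k .$$
We will extend each $r_i$ to a total element $t_i$ fixed by $\Sigma$.

Let $S$ act faithfully on a set $\Omega_0$ of size $|S|$. Take $P,\pi$ as in (2), and a set $N$ of size $|S|$. Put
$$\Omega=\Omega_0\sqcup(P\times N),\qquad F=\{\pi\}\times N.$$
Let $S$ act on $P\times N$ through the first coordinate, and identify $S$ with its faithful action on $\Omega$.

Since $|F|=|\Omega|$ is infinite, there are injections $n_1,n_2:\Omega\setminus\operatorname{dom}r_1\to F$ such that
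$$n_1(z)=n_2(z')\iff z=z'\in\operatorname{dom}k .$$
Since $r_ir_i^*<g$, we have $r_ir_i^*\notin\Sigma$, so the range of $r_i$ misses $F$. Therefore
$$t_i=r_i\cup n_i$$
is an injection defined on all of $\Omega$. Let $S'$ be the inverse monoid generated by $S,t_1,t_2$. Then $|S'|=|S|$.

If $r_1=r_2=r$ and $k=1$, we abbreviate the datum to $(\Sigma,g,r)$. In that case $t_1=t_2$, and we call this element $t$.

**Lemma 3.** *The following hold for $s\in S$ and $i,j\in\{1,2\}$.*

- **(R1)** *$t_i$ is total, $r_i\le t_i$, and $t_1^*t_2=k$.*
- **(R2)** *If $s\in\Sigma$, then $st_i=t_i$.*
- **(R3)** *If $s^*s\notin\Sigma$, then $st_i=sr_i$.*
- **(R4)** *If $s\notin\Sigma$, then*
$$t_i^*st_j=\begin{cases}t_i^*sr_j&\text{if }g\le sr_jr_j^*s^*,\\ r_i^*st_j&\text{otherwise.}\end{cases}$$

*Proof.* For (R1), note that $t_1^*t_2=r_1^*r_2\cup n_1^*n_2=k$. An element of $\Sigma$ fixes both $F$ and the range of $r_i$ pointwise, which gives (R2). If $s^*s\notin\Sigma$, then $s$ is nowhere defined on $F$, which gives (R3).

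If $s\notin\Sigma$, then $s$ maps no point of $F$ into $F$. Hence
$$t_i^*st_j=r_i^*sr_j\ \cup\ r_i^*sn_j\ \cup\ n_i^*sr_j .$$
If $g\not\le sr_jr_j^*s^*$, then $sr_jr_j^*s^*\notin\Sigma$. The range of $sr_j$ then misses $F$, so the third term is empty, as required.

Suppose $g\le sr_jr_j^*s^*$. If the second term were nonempty, (2) would give $s^*r_ir_i^*s\in\Sigma$, and so $g\le s^*r_ir_i^*s$. Then
$$g\le sr_jr_j^*s^*\le sgs^*\le r_ir_i^*<g,$$
which is impossible. So the second term is empty, as required. ∎

Every $w\in S'$ is a product of elements of $S$ and letters $t_i,t_i^*$. Let $\operatorname{len}(w)$ be the least possible number of these letters. Then $\operatorname{len}(w^*)=\operatorname{len}(w)$, and $\operatorname{len}(w)=0$ exactly when $w\in S$.

A *head* is an element $q$ given with a representation $q=st_i$, where $s\in S$ and $s^*s\in\Sigma$. We attach to it three elements of $S$:
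$$\bar q=sr_i,\qquad q^-=\bar q\bar q^*,\qquad q^+=sgs^* .$$
By (R2), $q$ is total. Since $\bar q\le q$, we have $\bar q=q^-q$. Since $r_ir_i^*<g\le s^*s$, we have
$$q^-<q^+ .$$

**Lemma 4.** *Let $p,q$ be heads and let $e\in S$ be an idempotent.*

- **(H1)** *If $w\in S'\setminus S$, then $w$ or $w^*$ has the form $q_0w'$, where $q_0$ is a head and $\operatorname{len}(w')<\operatorname{len}(w)$.*
- **(H2)** *If $e\le qq^*$, then $e\le q^-$.*
- **(H3)** *Either $eq=e\bar q$, or both $qq^*\le e$ and $q^+\le e$.*
- **(H4)** *If $p^*q\notin S$, then $pp^*\le q^-$ or $q^+\le p^-$.*

*Proof.* (H1) Any subword $t_i^*st_j$ can be shortened, by (R1) and (R2) if $s\in\Sigma$, and by (R4) otherwise. So in a shortest word all unstarred letters precede all starred ones. After inverting if necessary, the word begins with $st_i$. Minimality and (R3) give $s^*s\in\Sigma$.

(H2) The ranges of $q$ and $\bar q$ have the same intersection with $\Omega_0$. Thus $e$ and $eq^-$ act identically on $\Omega_0$, where $S$ acts faithfully.

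(H3) Write $q=st_i$. If $s^*es\notin\Sigma$, apply (R3) to $es$ to get $eq=e\bar q$. If $s^*es\in\Sigma$, then $eq=s(s^*es)t_i=q$, so $qq^*\le e$. In this case also $g\le s^*es$, so $sgs^*\le e$.

(H4) By (R1), (R2) and (R4), the element $p^*q\notin S$ equals $\bar p^*q$ or $p^*\bar q$.

In the first case, apply (H3) to $q$ and $e=p^-$. Its first alternative would give $\bar p^*q=\bar p^*\bar q\in S$. Hence $q^+\le p^-$.

In the second case $\bar q^*p\notin S$. The same argument, applied to $p$ and $e=q^-$, gives $pp^*\le q^-$. ∎

Call an inverse monoid *short* if it has no strictly decreasing $\omega_1$-sequence of idempotents.

**Lemma 5.** *If $S$ is short, then so is $S'$.*

*Proof.* Define the rank of an idempotent $f\in S'$ to be the least $\operatorname{len}(w)$ with $f=ww^*$. If $S'$ is not short, it has a strictly decreasing sequence $(f_\xi)_{\xi<\omega_1}$ of constant rank $n$. Choose one with $n$ least. Since $S$ is short, $n>0$.

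Write $f_\xi=w_\xi w_\xi^*$ with $\operatorname{len}(w_\xi)=n$. If $w_\xi^*=qw'$ as in (H1), then $f_\xi=w'^*w'$ has smaller rank. Hence $w_\xi=q_\xi w'_\xi$, with $q_\xi$ a head and $\operatorname{len}(w'_\xi)<n$.

Fix $\xi$. For $\eta>\xi$ we have $f_\eta\le q_\xi q_\xi^*$, so the idempotents $q_\xi^*f_\eta q_\xi$ strictly decrease with $\eta$. Whenever $q_\xi^*q_\eta\in S$, this idempotent has rank less than $n$. By minimality of $n$, that happens for only countably many $\eta$. Passing to a subsequence, we may assume $q_\xi^*q_\eta\notin S$ whenever $\xi<\eta$.

Let $\xi<\eta$. If $q_\xi q_\xi^*\le q_\eta^-$, then $f_\eta\le q_\eta^-$, so $w_\eta=q_\eta^-w_\eta=\bar q_\eta w'_\eta$ has length less than $n$. This is impossible, so (H4) gives
$$q_\eta^+\le q_\xi^-<q_\xi^+.$$
The sequence $(q_\xi^+)$ contradicts the shortness of $S$. ∎

## 4. The iteration

Let $S_0$ be the inverse monoid of partial bijections of $\mathbb N$ generated by $h(n)=n+2$ and the transposition $\tau=(0\ 1)$. It is countably infinite, $h$ and $\tau$ are total, and
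$$hh^*<1,\qquad \tau\ne1=\tau^2,\qquad \tau h=h.$$

Put $\mu=\beth_{\omega_1}$. We build a continuous increasing chain $(S_\alpha)_{\alpha\le\mu}$ with $|S_\alpha|\le|\alpha|+\aleph_0$. Let $S_\alpha=S_0$ for $\alpha\le\omega$.

For each $\nu<\omega_1$, use the stages in $[\beth_\nu,\beth_{\nu+1})$ to list all tuples $(D,g,r_1,r_2,k)$ with $D\subseteq S_{\beth_\nu}$ and $g,r_1,r_2,k\in S_{\beth_\nu}$. List each tuple $\beth_{\nu+1}$ times.

At stage $\alpha$, take the listed tuple and let $\Sigma$ be the upward closure of $D$ in $S_\alpha$. If $(\Sigma,g,r_1,r_2,k)$ is a datum over $S_\alpha$, let $S_{\alpha+1}$ be the extension from Section 3. Otherwise let $S_{\alpha+1}=S_\alpha$.

From now on, $S=S_\mu$. Every tuple taken from some $S_\delta$, $\delta<\mu$, is listed at $\mu$ many stages.

The *complexity* of $w\in S_{\alpha+1}\setminus S_\alpha$ is $(\alpha+1,\operatorname{len}(w))$, with length computed over $S_\alpha$. Elements of $S_0$ have complexity $(0,0)$. Complexities are ordered lexicographically.

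**Lemma 6.** *Let $\delta<\mu$ and let $f\in S\setminus S_\delta$ be an idempotent. There is an idempotent $\hat f\in S_\delta$ such that, for all idempotents $e\in S_\delta$,*
$$f\le e\ \Rightarrow\ \hat f\le e,\qquad\qquad e\le f\ \Rightarrow\ e<\hat f .$$

*Proof.* Say $f\in S_{\alpha+1}\setminus S_\alpha$, where $\alpha\ge\delta$. Since $f=f^*$, (H1) gives $f=qw'$ with $\operatorname{len}(w')<\operatorname{len}(f)$. Let $e\in S_\alpha$ be an idempotent.

If $f\le e$, then $f=eqw'$. The equality $eq=e\bar q$ would shorten $f$, so (H3) gives $q^+\le e$. If $e\le f$, then $e\le qq^*$, so (H2) gives $e\le q^-<q^+$.

Thus $q^+$ has the required properties over $S_\alpha$. If $q^+\in S_\delta$, we are done. Otherwise repeat with $q^+$ in place of $f$. The stages decrease, so the process ends, and both implications are preserved at each repetition. ∎

**Lemma 7.** *Every closed submonoid $\Theta$ of $S$ equals $(\Theta\cap S_\delta)^\uparrow$ for some $\delta<\mu$.*

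*Proof.* We first prove a conditional version.

**Claim.** *Suppose $\theta\le\mu$ has cofinality $\omega_1$ and $S_\beta$ is short for all $\beta<\theta$. Then every closed submonoid $\Theta$ of $S_\theta$ is the upward closure in $S_\theta$ of $\Theta_\delta=\Theta\cap S_\delta$ for some $\delta<\theta$.*

Suppose not, and fix $\delta<\theta$. Choose $w\in\Theta$ of least complexity lying above no element of $\Theta_\delta$. Then $w\in S_{\alpha+1}\setminus S_\alpha$ for some $\alpha$ with $\delta\le\alpha<\theta$. Inverting if necessary, write $w=qw'$ as in (H1). Put $f_\delta=qq^*$. This idempotent has three properties.

- It belongs to $\Theta$, because $f_\delta\ge ww^*$.
- It does not belong to $S_\delta$. Otherwise (H2) gives $qq^*\le q^-$, so $q=\bar q$, which shortens $w$.
- It lies below every idempotent $e\in\Theta_\delta$. Indeed, $ew\in\Theta$ and $ew\le w$, so $ew$ also lies above no element of $\Theta_\delta$. Minimality of $w$ excludes $eq=e\bar q$, and (H3) gives $qq^*\le e$.

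Let $\hat f_\delta\in S_\delta$ be given by Lemma 6. Apply Fodor's lemma along a continuous cofinal $\omega_1$-sequence in $\theta$. This gives $\beta<\theta$ such that $\hat f_\delta\in S_\beta$ for cofinally many $\delta>\beta$. Among these $\delta$, choose an increasing $\omega_1$-sequence such that $f_\delta\in S_{\delta'}$ whenever $\delta<\delta'$ are terms of it.

For such $\delta<\delta'$ we have $f_\delta\in\Theta_{\delta'}$, so $f_{\delta'}\le f_\delta$. Lemma 6 at $\delta'$ gives $\hat f_{\delta'}\le f_\delta$. Since $\hat f_{\delta'}\in S_\beta\subseteq S_\delta$, Lemma 6 at $\delta$ then gives
$$\hat f_{\delta'}<\hat f_\delta .$$
This contradicts the shortness of $S_\beta$ and proves the Claim.

We now show by induction that every $S_\theta$ is short. The monoid $S_0$ is countable, and Lemma 5 handles successors. Suppose $\theta$ is a limit and $(f_\xi)_{\xi<\omega_1}$ is a strictly decreasing sequence of idempotents in $S_\theta$.

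If $\operatorname{cf}\theta\ne\omega_1$, then uncountably many terms lie in a single earlier $S_\beta$, a contradiction.

If $\operatorname{cf}\theta=\omega_1$, apply the Claim to the upward closure of $\{f_\xi:\xi<\omega_1\}$, which is a closed submonoid. We get $\delta<\theta$ such that for every $\xi$ there are $e\in S_\delta$ and $\eta<\omega_1$ with $f_\eta\le e\le f_\xi$. Any such $e$ is idempotent. Choosing these recursively gives a strictly decreasing $\omega_1$-sequence in $S_\delta$, again a contradiction.

Finally, apply the Claim with $\theta=\mu$. ∎

Let $M$ be the monoid of total elements of $S$. It is left cancellative. Put $M_h=\{u\in M:uh=h\}$. The next proposition collects what we need from the construction.

**Proposition 8.**

- **(S1)** *For every $s\in S$ there is $t\in M$ with $h^*t=s$.*
- **(S2)** *$|M_h|=|M|=\mu$.*
- **(S3)** *If $u,v,m_1,m_2\in M$ and $m_1^*m_2=u^*vv^*u$, then there are $t_1,t_2\in M$ with $t_iu=hm_i$ and $t_1v=t_2v$.*
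- **(S4)** *Every closed submonoid of $S$ is $D^\uparrow$ for some $D$ with $|D|<\mu$.*
- **(S5)** *Let $\ell\in M$, and let $\Theta$ be a closed submonoid all of whose elements are $\ge\ell\ell^*$. There is $t\in M$ with $th=\ell h$ such that, for all $w\ge\ell\ell^*$ in $S$,*
$$t^*wt=\begin{cases}1&\text{if }w\in\Theta,\\ hh^*&\text{if }w\notin\Theta.\end{cases}$$

*Proof.* (S1) Use a stage treating the datum $(\{1\},1,hs)$. Since $hh^*\ne1$, (R3) gives $h^*t=h^*hs=s$.

(S2) The datum $(\{1\},1,hh^*)$ is treated $\mu$ times. Each time it produces a total $t\ge hh^*$, so $t\in M_h$. This $t$ is new: otherwise (H2), applied to the head $t$, gives $tt^*\le t^-$, and so $t=\bar t=hh^*$, which is not total. Finally, $|S|\le\mu$.

(S3) Take $\Sigma=\{1\}$, $g=1$, $r_i=hm_iu^*$ and $k=vv^*$. This is a datum, since
$$r_ir_i^*\le hh^*<1,\qquad r_i^*r_i=uu^*,\qquad r_1^*r_2=uu^*vv^* .$$
The resulting elements satisfy $t_iu=r_iu=hm_i$. Also $(t_1v)^*(t_2v)=v^*kv=1$, so $t_1v=t_2v$ by (1).

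(S4) follows from Lemma 7.

(S5) Put $g=\ell\ell^*$ and $r=\ell hh^*$. Then $rr^*<g$ and $r^*r=hh^*$. By Lemma 7 and the bookkeeping, some stage $\alpha$ treats the datum $(\Sigma,g,r)$, where $\Sigma=\Theta\cap S_\alpha$ and $\Theta=\Sigma^\uparrow$. Let $t$ be the element added at that stage. Then $th=rh=\ell h$.

If $w\in\Theta$, choose $\sigma\in\Sigma$ below $w$. Then $t^*wt\ge t^*\sigma t=1$, so $t^*wt=1$.

For $w\ge g$ outside $\Theta$, we prove $t^*wt=r^*r$ by induction on complexity.

First let $w\in S_\alpha$. Since $w\ge rr^*$, we have $wr=r$ and $r^*w=r^*$. By (R4), $t^*wt$ is $t^*r$ or $r^*t$. Both equal $r^*r$.

Now let $w\in S_{\beta+1}\setminus S_\beta$ with $\beta\ge\alpha$. The hypothesis and conclusion are invariant under inversion, so we may write $w=qw'$ as in (H1). We have $g\le ww^*\le qq^*$, so $g\le q^-$ by (H2). Put
$$\bar w=q^-w=\bar qw' .$$
Then $g\le\bar w\le w$. In particular $\bar w\notin\Theta$, and $\bar w$ has smaller complexity than $w$. It suffices to prove
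$$t^*q=t^*\bar q, \tag{3}$$
because then $t^*wt=t^*\bar wt=r^*r$ by induction.

Note that $qq^*\not\le tt^*$. Otherwise $g\le tt^*$, and (H2) at stage $\alpha$ would give $g\le rr^*$.

If $\beta>\alpha$, apply (H3) to $e=tt^*\in S_\beta$. It gives $tt^*q=tt^*\bar q$, and (3) follows.

If $\beta=\alpha$, write $q=st$. Since $q\ne t$, (R2) gives $s\notin\Sigma$. Since $g\le q^-=srr^*s^*$, the first case of (R4) gives (3). ∎

## 5. The dynamical ideal

Let $X$ be the direct limit of the right $M$-sets $M\to M\to\cdots$, where each arrow is the injection $m\mapsto hm$. Write $o_n$ for the identity element in the $n$th copy. Thus
$$X=\bigcup_{n<\omega}o_nM,\qquad o_n=o_{n+1}h,\qquad |X|=\mu .$$
By left cancellation, $m\mapsto xm$ is injective for every $x\in X$.

Let $\Gamma$ be the group of permutations of $X$ that commute with the right action of $M$. Let $I$ consist of all subsets of the sets $xM$. This is a dynamical ideal, and $\operatorname{pstab}(xM)$ is the point stabilizer $\Gamma_x$. Since $1\notin hM$, we have $o_{n+1}\notin o_nM$ for all $n$. Hence $X\notin I$.

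Define an $S$-valued "distance" by $d(o_nu,o_nv)=u^*v$. This does not depend on $n$, because $h^*h=1$. It satisfies
$$d(x,x)=1,\qquad d(y,x)=d(x,y)^*,\qquad d(x,y)d(y,z)\le d(x,z),$$
$$d(xu,yv)=u^*d(x,y)v\qquad(u,v\in M).$$
In particular $d(zu,zv)=u^*v$ for every $z$, so $\Gamma$ preserves $d$. By (1),
$$xu=yu\iff d(x,y)\ge uu^*. \tag{4}$$
For $a\in X$, put $Y_a=\{y\in X:yh=a\}$.

**Lemma 9.**

1. *$\Gamma$ is transitive on $X$. For $a\in X$ and $f\in M$, the set $\{y:yf=a\}$ is a single $\Gamma_a$-orbit. Also $|Y_a|=\mu$.*
2. *For all $x\in X$ and $s\in S$, there is $y$ with $d(x,y)=s$.*
3. *If $b\in Y_a$, then $\Gamma_a\cdot(bM)$ is cofinal in $I$, and every open subgroup has a $\Gamma_a$-conjugate containing $\Gamma_b$.*
4. *The ideal is dynamically closed.*

*Proof.* 1. Given $m,f\in M$, use (S1) to find $t\in M$ with $h^*t=mf^*$. Then $(hm)^*tf=1$, so
$$tf=hm. \tag{5}$$
Hence $(o_{n+1}t)f=o_nm$. Thus every equation $yf=a$ has a solution $y\in X$.

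For any $x,y$, the map $xm\mapsto ym$ is an isomorphism $xM\to yM$. For any sufficiently large $n$, write $x=o_nf$ and choose $y'$ with $y'f=y$. Then $o_nm\mapsto y'm$ extends this isomorphism. Alternating this step with the same step for the inverse map, $\omega$ times, gives an element of $\Gamma$ taking $x$ to $y$.

If $xf=yf=a$, this automorphism fixes $a$. Finally, if $b\in Y_a$ then $bM_h\subseteq Y_a$, so $|Y_a|=\mu$.

2. We have $d(o_0,o_1t)=h^*t$. Use (S1) and transitivity.

3. Let $x\in X$ satisfy $a=xf$ for some $f\in M$. The sets $xM$ of this kind are cofinal in $I$. By (5), choose $u\in M$ with $uf=h$. Choose $\gamma$ with $\gamma x=bu$. Then $\gamma a=buf=a$. Moreover $\gamma(xM)\subseteq bM$ and $\Gamma_b\le\gamma\Gamma_x\gamma^{-1}$. Both assertions follow.

4. Suppose $\Gamma_x$ fixes $y$. Write $x=zu$ and $y=zv$. By parts 1 and 2, there is $\gamma$ with $d(z,\gamma z)=uu^*$. By (4), $\gamma$ fixes $x$. It therefore fixes $y$, so $vv^*\le uu^*$. Hence $u^*v\in M$ and $y=x(u^*v)\in xM$. So $xM$ is the fixed-point set of its pointwise stabilizer. ∎

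By part 3, the ideal has cofinal orbits, and $W\models\mathsf{AC_{WO}}$ by Theorem 1. We next show that $d$ detects every open subgroup.

**Lemma 10.** *Let $\Gamma_x\le H\le\Gamma$, and put $\Theta(H,x)=\{d(x,\gamma x):\gamma\in H\}$. Then $\Theta(H,x)$ is a closed submonoid, and for every $\gamma\in\Gamma$,*
$$\gamma\in H\iff d(x,\gamma x)\in\Theta(H,x).$$
*Moreover, $H$ is generated by $\Gamma_x$ together with fewer than $\mu$ elements.*

*Proof.* Define a $\Gamma$-invariant equivalence relation $E$ on $X$ by
$$\gamma x\mathrel E\gamma'x\iff\gamma H=\gamma'H.$$
Then $\Theta=\Theta(H,x)$ is the set of distances of $E$-related pairs. The main point is the following statement:
$$\text{if } y\mathrel Ez\text{ and }d(y',z')\ge d(y,z),\text{ then }y'\mathrel Ez'. \tag{6}$$

To prove it, write $y=ou$ and $z=ov$ with $o\in X$. Put $s=d(y,z)=u^*v$ and $e=ss^*=u^*vv^*u$. Since $\Gamma$ is transitive, $o'u\mathrel Eo'v$ for every $o'\in X$.

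*Step 1: if $d(y_1,y_2)=e$, then $y_1\mathrel Ey_2$.* Write $y_i=o_nm_i$. Take $t_1,t_2$ from (S3), and put $z_i=o_{n+1}t_i$. Then $y_i=z_iu\mathrel Ez_iv$, and $z_1v=z_2v$.

*Step 2: if $d(y_1,y_2)\ge e$, then $y_1\mathrel Ey_2$.* Write $y_i=o_nm_i$, and choose $y_3$ with $d(o_n,y_3)=m_1e$. Then $d(y_1,y_3)=e$ and $d(y_2,y_3)=m_2^*m_1e=e$. Apply Step 1 twice.

*Step 3.* In (6), move the pair $(y',z')$ by an element of $\Gamma$ so that $z'=z$. Then
$$d(y,y')\ge d(y,z)d(z,y')\ge ss^*=e.$$
Step 2 gives $y'\mathrel Ey\mathrel Ez$. This proves (6).

By (6), $\Theta$ is upward closed, and two points are $E$-related exactly when their distance lies in $\Theta$. This gives the stated criterion for membership in $H$.

Clearly $1\in\Theta$ and $\Theta^*=\Theta$. Given $s,s'\in\Theta$, choose $y=ou$ and $z=ov$ with $d(y,z)=s$. Choose $z'$ with $d(o,z')=vs'$. Then $d(z,z')=s'$ and $d(y,z')=ss'$. Since $y\mathrel Ez\mathrel Ez'$, we get $ss'\in\Theta$.

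Finally, write $\Theta=D^\uparrow$ with $|D|<\mu$, using (S4). For each $s\in D$ choose $\gamma_s\in H$ with $d(x,\gamma_sx)=s$. Let $H'\le H$ be generated by $\Gamma_x$ and these elements. Then $\Theta(H',x)\supseteq D^\uparrow=\Theta$. The membership criterion for $H'$ gives $H'=H$. ∎

The following strengthening of cofinal orbits is the key property of the action.

**Proposition 11.** *Let $b\in Y_a$. For every proper open subgroup $B<\Gamma_a$ and every open subgroup $C\le\Gamma_b$, some $\Gamma_a$-conjugate $B'$ of $B$ satisfies*
$$B'\cap\Gamma_b=C .$$

*Proof.* Choose $x$ such that $\Gamma_x\le C$ and $b=x\ell$ for some $\ell\in M$. By (4), $d(x,\gamma x)\ge\ell\ell^*$ for all $\gamma\in\Gamma_b$. So (S5) applies to $\Theta(C,x)$. Let $t$ be the element it provides, and put $y=xt$. Then $yh=x\ell h=a$.

For $\gamma\in\Gamma_b$, Lemma 10 and (S5) give
$$d(y,\gamma y)=t^*d(x,\gamma x)t=\begin{cases}1&\text{if }\gamma\in C,\\ hh^*&\text{if }\gamma\notin C.\end{cases}$$
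In particular $C\le\Gamma_y$. Since $y\in Y_a$, Lemma 9(3) gives a $\Gamma_a$-conjugate $B'$ of $B$ containing $\Gamma_y$. Thus $C\le B'\cap\Gamma_b$.

Suppose some $\gamma\in B'\cap\Gamma_b$ lies outside $C$. Then $hh^*\in\Theta(B',y)$. By (4), every $\gamma'\in\Gamma_a$ satisfies $d(y,\gamma'y)\ge hh^*$. Lemma 10 then gives $\Gamma_a\le B'$, contradicting that $B$ is proper. ∎

## 6. Proof of Theorem 2

In this section, "well-orderable" means well-orderable in $W$.

**Lemma 12.** *Let $T\in W$ be $\Gamma_a$-invariant but not pointwise fixed by $\Gamma_a$, and let $b\in Y_a$. Then every $\Gamma_b$-orbit in $W$ embeds $\Gamma_b$-equivariantly into $T$. Moreover, $T$ is not well-orderable.*

*Proof.* Some point of $T$ has a proper open stabilizer $B$ in $\Gamma_a$. By Proposition 11, every open $C\le\Gamma_b$ is the stabilizer in $\Gamma_b$ of a point of $T$. The orbit of that point is a copy of $\Gamma_b/C$. This proves the first assertion.

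There is no minimal open subgroup, because $\Gamma_y<\Gamma_x$ whenever $y\in Y_x$, by Lemma 9(1). If an open $C_0\le\Gamma_b$ fixed $T$ pointwise, a proper open subgroup of $C_0$ could not occur as a stabilizer. So $T$ is not well-orderable. ∎

In particular, neither $X$ nor any $Y_a$ is well-orderable.

**Lemma 13.** *If $A,T\in W$, $|A|\le\mu$, and $T$ is not well-orderable, then $A\preceq T$.*

*Proof.* Choose $a$ such that $T$ is $\Gamma_a$-invariant. Choose $b\in Y_a$ and $c\in Y_b$. The set $Z=\{z:zh^2=b\}$ is a $\Gamma_b$-orbit, so $Z\preceq T$ by Lemma 12.

The sets $Y_{cu}$, for $u\in M_h$, are $\mu$ pairwise disjoint subsets of $Z$. Each is $\Gamma_c$-invariant and not well-orderable.

Choose $a'$ such that $\Gamma_{a'}$ fixes $c$ and stabilizes $A$, and choose $b'\in Y_{a'}$. The set $A$ has at most $\mu$ orbits under $\Gamma_{b'}$. Assign to these orbits distinct sets $Y_{cu}$. By Lemma 12, each orbit embeds $\Gamma_{b'}$-equivariantly into its assigned set. The union of these embeddings lies in $W$. Hence $A\preceq Z\preceq T$. ∎

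**Proof of (a) and (e).** By Lemma 13, $X$ injects into every non-well-orderable set.

Given $a\in X$, choose $b\in Y_a$ and $\gamma$ with $\gamma b=b\tau$. Since $\tau h=h$, we have $\gamma\in\Gamma_a$. Since $\tau^2=1$, the element $\gamma$ interchanges the distinct points $b$ and $b\tau$. So no open subgroup preserves a linear order on $X$. This proves (a).

It follows that every linearly orderable set is well-orderable. Together with $\mathsf{AC_{WO}}$, this gives (e).

**Proof of (b).** Let $A\in W$ be $\Gamma_a$-invariant. Every $\Gamma_a$-orbit in $A$ has size at most $\mu$, since open subgroups have index at most $|X|=\mu$. By Lemmas 12 and 13 and the Cantor–Bernstein theorem, each orbit is either a singleton or equinumerous with $X$ in $W$.

The set of orbits is well-orderable, so $\mathsf{AC_{WO}}$ lets us choose the bijections simultaneously. Thus
$$A\approx(X\times\kappa)\sqcup\lambda \tag{7}$$
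for some well-ordered cardinals $\kappa,\lambda$.

**Proof of (c) and (d).** For a set $A\in W$, define
$$\kappa(A)=\min\{|A\setminus A_0| : A_0\subseteq A,\ A_0\in W\text{ well-orderable}\}.$$

Lemma 13 gives $X\times\mu\approx X$ and $X\sqcup1\approx X$. So in (7) we may arrange that either $\kappa=0$ or $\mu\le\kappa\le\lambda$. Then $\lambda=|A|$.

Also $\kappa=\kappa(A)$. Indeed, removing the part $\lambda$ leaves $\kappa$ points, while any well-orderable subset omits a point from each of the $\kappa$ copies of $X$. Therefore
$$A\approx(X\times\kappa(A))\sqcup|A|. \tag{8}$$

Suppose $f\in W$ is a partial function from $A$ onto $B$. Then $|B|\le|A|$. If $A_0\subseteq A$ is well-orderable, so is $f[A_0]$, and $B\setminus f[A_0]\subseteq f[A\setminus A_0]$. Hence $\kappa(B)\le\kappa(A)$. By (8), $B\preceq A$. This proves the Partition Principle.

Applying the same observation to the inverse of an injection, we obtain
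$$B\preceq A\iff \kappa(B)\le\kappa(A)\ \text{ and }\ |B|\le|A| .$$
So the cardinals of $W$ are ordered like a class of pairs of ordinals under the product order. Every nonempty set of such pairs has a minimal element. Every infinite sequence of them has an infinite subsequence that is nondecreasing in both coordinates. This proves (d).

**Proof of (f).** Suppose $\mathcal C\subseteq I$ supports a cone measure. Then any two cofinal subsets of $\mathcal C$ in $W$ meet, since the first contains a cone.

Choose $a$ such that $\mathcal C$ is $\Gamma_a$-invariant, and choose $b\in Y_a$ and $b'\in Y_b$. Choose $c\in\mathcal C$ and $x\in X$ with
$$b'M\subseteq c\subseteq xM .$$
By Lemma 9(3), the orbit $\Gamma_bc$ is cofinal. Let $H$ be the setwise stabilizer of $c$.

Fix $u\in M_h$ and choose $\gamma$ with $\gamma b=bu$. Since $buh=a$, we have $\gamma\in\Gamma_a$ and $\Gamma_b\le\Gamma_{bu}\le\Gamma_a$. Hence the two orbits
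$$\Gamma_{bu}\,c\qquad\text{and}\qquad\Gamma_{bu}\,\gamma c=\gamma\,\Gamma_b\,c$$
are cofinal subsets of $\mathcal C$ belonging to $W$. They meet, so $\gamma'\gamma\in H$ for some $\gamma'\in\Gamma_{bu}$. This element of $H$ takes $b$ to $bu$. As $u\in M_h$ was arbitrary, the $H$-orbit of the point $b\in c$ has size $\mu$.

On the other hand, $\Gamma_x$ acts trivially on $c$, and by Lemma 10 the group $H$ is generated by $\Gamma_x$ and fewer than $\mu$ further elements. So $H$ induces a group of fewer than $\mu$ permutations of $c$. This contradiction proves (f) and completes the proof of Theorem 2. ∎
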